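\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\kv}{\overline{k}_v}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\End}{\mathrm{End}}
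\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\para}[1]{\medskip\noindent\emph{#1.}\ }

\title[The $p$-adic distance to CM points]{The $p$-adic distance to CM points,\\ and integrality on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Herrero, Menares and Rivera-Letelier conjectured that the $p$-adic distance from a singular modulus to a fixed algebraic number is at least a negative power of its degree. We prove this for CM points on any Shimura variety of abelian type. We then show that a Shimura curve over a totally real field has only finitely many CM points that are $S$-integral with respect to a given algebraic point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

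A principle due to Ih predicts that only finitely many special points on a curve are $S$-integral with respect to a given non-special point. Baker, Ih and Rumely \cite{BIR} proved it for torsion points on $\mathbf{G}_m$ and on elliptic curves. For CM points on the $j$-line, Habegger \cite{Ha} proved finiteness with respect to any algebraic number $\alpha$, when $S$ contains no finite place (see also \cite{BHK, Li}). Herrero, Menares and Rivera-Letelier \cite{HMR} proved it for any finite $S$, when $\alpha$ is itself a singular modulus.

To reach an arbitrary $\alpha$, the latter authors conjectured \cite[Conjecture 1.3]{HMR} that for every prime $p$ there is a constant $C$ with
\begin{equation}\label{conj}
-\log|j-\alpha|_p\le C\log(2[\Q(j):\Q])
\end{equation}
for all singular moduli $j\neq\alpha$. They proved \eqref{conj} when $\alpha$ is a singular modulus. A related estimate for particular primes and discriminants is in \cite{Wa}. On compact Shimura curves over $\Q$, Rodriguez \cite{Ro} has bounded the archimedean distance to a fixed CM point.

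We prove \eqref{conj} in all dimensions, and the finiteness statement on all Shimura curves. Both rest on a lower bound for linear forms in $p$-adic periods. Its role is easiest to see on the $j$-line, which we discuss informally in \S~\ref{ideas}. The precise statements are in \S~\ref{statement}.

\subsection{The main ideas on the $j$-line}\label{ideas}

\para{Review of Habegger's strategy} Let $j$ have discriminant $-D$. If $j-\alpha$ is an $S$-unit, then the height of $j$ is, up to $O(1)$, the sum of its local heights relative to $\alpha$ at the places in $S$. Three estimates rule this out for large $D$. The height is $\gg\log D$, by work of Colmez \cite{Co}. Few conjugates of $j$ are close to $\alpha$. Finally, no single conjugate is extremely close to $\alpha$.

The third estimate is the difficult one at a supersingular prime $p$. If the formal group of the elliptic curve $A$ with invariant $\alpha$ is a quasicanonical lifting \cite{Gr}, singular moduli may accumulate at $\alpha$, and deformation theory gives no bound. Liouville's inequality does give a bound, but it allows one conjugate to account for the whole height.

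\para{A fixed vertical cycle} A singular modulus congruent to $\alpha$ modulo $p^m$ gives an endomorphism $u$ of $A$ modulo $p^m$. The graph of $u$ has degree of the order of $D$, which is too large to be useful. We replace these moving cycles by a single subvariety of a special fibre. Let $f_1,\dots,f_4$ be a basis of the endomorphisms of the reduction $\overline A$, and let $Y\subset\overline A{}^4$ be the image of $(f_1,\dots,f_4)$. Writing $u$ in this basis, we obtain an invariant differential $\omega$ on $A^4$, of logarithmic height $O(\log D)$, whose crystalline restriction to $Y$ vanishes modulo $p^m$. Only $\omega$ depends on $j$.

To this precision, the formal primitive $\ell$ of $\omega$ extends from the origin to a whole tube around $Y$. Since $Y$ is proper, line bundles on the tube have few sections. The polynomials in $\ell$ and in the rational functions on $A^4$ therefore satisfy many congruences, and a determinant of their Taylor coefficients is highly divisible by $p$. Comparing with its height gives $m\ll\log D$.

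We use interpolation determinants in the manner of Laurent \cite{La}. Adjoining a factor $\Ga$ is a device of Hirata-Kohno, and expanding logarithms rather than exponentials is one of Chudnovsky; they are combined for complex periods in \cite{DH, Ga}. Counting sections on infinitesimal neighbourhoods is familiar from algebraicity criteria, see \cite{Bo}.

\para{Other Shimura curves} Over a totally real field we also need the first two estimates, for CM orders of any conductor and at places of bad reduction. We obtain the first from congruences among Galois conjugates at inert primes, following the discriminant argument of Bombieri and Zannier \cite{BZ}. We obtain the second by cutting a quadric into conics. No equidistribution theorem is used.

\subsection{Statement}\label{statement}

\para{Distances} Let $k\subset\Qb$ be a number field. For each place $v$ of $k$ we fix an embedding of $\Qb$ in an algebraic closure $\kv$ of $k_v$, whose absolute value extends the standard one on $\Q$. Given a quasiprojective variety over $k$, we fix a projective embedding and denote by $\lambda_v(z,\alpha)\geq 0$ minus the logarithm of the $v$-adic chordal distance between two points.

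\begin{theoA}\label{A}
Let $X$ be a model over $k$ of a connected component of a Shimura variety of abelian type. Let $\alpha\in X(k)$, and let $v$ be a finite place of $k$. There is a constant $C$ such that
$$\lambda_v(z,\alpha)\le C\log(2[k(z):k])$$
for all CM points $z\neq\alpha$ of $X$.
\end{theoA}

For the $j$-line this is the conjecture \eqref{conj}.

\para{Local heights on Shimura curves} Let $F$ be a totally real field of degree $d$, and let $B$ be a quaternion algebra over $F$ split at exactly one real place. By a \emph{Shimura curve} we mean a quotient $X=\Gamma\backslash\mathfrak{H}$ of the upper half-plane by an arithmetic group attached to $B$, with its canonical $\Qb$-structure. We take a model over $k$, and a projective embedding of its smooth compactification. For $\alpha\in X(k)$ and $z\in X(\Qb)-\{\alpha\}$ with Galois orbit $O(z)$ over $k$, put
$$h_{\alpha,v}(z):=\frac{[k_v:\Q_v]}{[k:\Q]}\cdot\frac{1}{|O(z)|}\sum_{z'\in O(z)}\lambda_v(z',\alpha),\qquad h_\alpha:=\sum_v h_{\alpha,v}.$$
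Then $h_\alpha$ is a Weil height for the divisor $\alpha$. For a finite set $S$ of places containing the infinite ones, $z$ is \emph{$S$-integral with respect to $\alpha$} if $h_{\alpha,v}(z)=0$ for all $v\notin S$.

\begin{theoA}\label{B}
Let $X$ be a Shimura curve and let $\alpha\in X(k)$. Along any sequence of distinct CM points $z$, we have $h_\alpha(z)\to\infty$ and
$$h_{\alpha,v}(z)/h_\alpha(z)\to 0\qquad\text{for every place $v$ of $k$.}$$
In particular, for every finite $S$, only finitely many CM points are $S$-integral with respect to $\alpha$.
\end{theoA}

\begin{rema}
The point $\alpha$ may be CM or not. When $B=M_2(\Q)$ it cannot be a cusp, since singular moduli are algebraic integers. The proof uses the Brauer--Siegel theorem, and it is not effective.
\end{rema}

\para{Siegel's theorem for CM points} Suppose that $X$ is compact. Applying Theorem~\ref{B} to a pole, we find that \emph{a nonconstant function in $\Qb(X)$ takes $S$-integral values at only finitely many CM points}. In particular, a parametrisation of an elliptic curve by $X$ sends only finitely many CM points to $S$-integral points. On the $j$-line, Theorem~\ref{B} shows that $j-\alpha$ is an $S$-unit for only finitely many singular moduli $j$; this was deduced from \eqref{conj} in \cite{HMR}.

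\para{Linear forms in $p$-adic periods} Let $G$ be an abelian variety over $k$ with good reduction at a finite place $v$, and let $\Omega(G)$ be its space of invariant differentials. Let $Y$ be an abelian subvariety of the geometric special fibre $\overline G$. Comparison of de Rham and rigid cohomology, followed by restriction, gives a linear map
$$\res_Y\colon\Omega(G)\otimes\kv\to H^1_{\rm rig}(Y)\otimes\kv.$$
Its entries are closely related to Andr\'e's $p$-adic periods \cite{AF}. Fix a norm on the target and a basis of $\Omega(G)$. For $\omega\in\Omega(G)\otimes\Qb$, let $h(\omega)$ be $1$ plus the absolute logarithmic affine height of its coordinates.

\begin{theoA}\label{C}
For every $d_0\geq1$ there is a constant $C$ with the following property. If $\omega$ is defined over an extension of $k$ of degree at most $d_0$ and $\res_Y(\omega)\neq0$, then
$$\|\res_Y(\omega)\|\geq\exp(-C\,h(\omega)).$$
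\end{theoA}

\subsection{Organisation of the paper}
In \S~\ref{structure} we reduce Theorems \ref{A} and \ref{B} to three propositions. Theorem~\ref{C} is proved in \S~\ref{periods}, which can be read on its own. We apply it to the distance to CM points in \S~\ref{distance}, and we study Galois orbits on Shimura curves in \S~\ref{orbits}. The appendix contains two counting lemmas.

\section{Structure of the proof}\label{structure}

Implied constants may depend on the fixed varieties, on $\alpha$ and $v$, and on $\eps>0$ where it appears. We may and do enlarge $k$ whenever convenient.

\subsection{Siegel varieties}
Let $\cA_{g,n}$ be the moduli scheme of principally polarised abelian varieties of dimension $g$ with full level $n\geq3$, and let $A_z$ be the fibre at a point $z$. For $u\in\End(A_z)$ put $\|u\|:=\Tr(uu^\dagger)^{1/2}$, where $\dagger$ is the Rosati involution and the trace is taken on $H^1$. If $z$ is a CM point, some endomorphism has separable characteristic polynomial on $H^1$. We define the \emph{size} $\|z\|\geq\sqrt2$ to be the least norm of such an endomorphism. It is invariant under Galois conjugation.

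\begin{prop}\label{approx}
Let $\alpha\in\cA_{g,n}(k)$ and let $v$ be a place of $k$. There is a constant $\kappa$, equal to $1$ if $v$ is finite, such that
$$\lambda_v(z,\alpha)\ll(\log\|z\|)^\kappa$$
for all CM points $z\neq\alpha$.
\end{prop}

This will be proved in \S~\ref{distance}.

\begin{proof}[Proof of Theorem \ref{A}]
By the definition of abelian type, there are a finite surjection $X'\to X$ and a quasifinite morphism $X'\to\cA_{g,n}$ over $\Qb$, such that the preimages of CM points are sent to CM points. If $z$ is close to $\alpha$, there are preimages $z'$, $\alpha'$ with $\lambda_v(z,\alpha)\ll1+\lambda_v(z',\alpha')$. A morphism is Lipschitz near $\alpha'$, and degrees change by bounded factors. Discarding finitely many $z$, we may thus assume that $X=\cA_{g,n}$.

It remains to bound $\|z\|$ by a power of $2[k(z):k]$. Let $\Delta$ be the absolute discriminant of the centre of $\End(A_z)$. By \cite[\S~5]{Ts}, the degree $[k(z):k]$ is $\gg$ a positive power of $\Delta$. By \cite[Theorem 3.1]{PT}, a reduced period matrix of $A_z$ has algebraic entries of bounded degree, and of multiplicative height polynomial in $\Delta$. Hence $\End(A_z)\subset M_{2g}(\Z)$ is cut out by linear equations of polynomial height, and by Cramer's rule $\End(A_z)\otimes\Q$ has a basis of integer matrices of polynomial size. On this space, the discriminant of the characteristic polynomial is a nonzero polynomial of bounded degree. It is therefore nonzero at some combination of the basis with bounded integer coefficients. As $\dagger$ is the symplectic adjoint, this combination has polynomial norm.
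\end{proof}

\subsection{Shimura curves}\label{setup}
Under the covering attached to a subgroup of finite index in $\Gamma$, the local and global heights relative to $\alpha$ pull back, up to $O(1)$, to sums of those relative to the preimages of $\alpha$. So in proving Theorem~\ref{B} we may shrink $\Gamma$. Fix a maximal order $\OO_B$ and a small principal congruence subgroup $U\subset\widehat\OO_B^\times$. We assume that $\Gamma$ consists of elements of $B\cap U$ of reduced norm $1$. Then $X$ has a finite map to the canonical model $X_U$ over $F$ of the ad\`elic Shimura curve of level $U$.

\para{An abelian scheme} Choose a CM quadratic extension $F'\subset B$ of $F$, and a totally imaginary $\theta$ with $F'=\Q(\theta)$. Give $V:=B$ the alternating form $\Tr_{F/\Q}\,\mathrm{trd}(x\theta\overline y)$. Each $\tau\in\mathfrak H$ defines a complex structure on $V\otimes\R$. At the split place of $F$, it is left multiplication by a square root of $-1$ fixing $\tau$. At the other real places, it is right multiplication by a square root of $-1$ in $F'\otimes\R$. For the appropriate signs, the form is a polarisation.

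Fix a self-dual lattice in $V$. After shrinking $\Gamma$ we obtain a nonconstant morphism
$$\iota\colon X\to\cA_{2d,12},$$
which is defined over $\Qb$ because it preserves CM points. Write $A_z$ for $A_{\iota(z)}$. An order of $F'$ acts on this family by right multiplication, with $\dagger$ inducing complex conjugation. Replacing $\theta$ by a multiple, we assume that $\theta$ lies in that order. All these data may be taken to be defined over $k$. In $\Omega(A_z)$, one conjugate pair of embeddings of $F'$ occurs with multiplicities $(1,1)$, and the other pairs occur with multiplicities $(2,0)$.

Call an endomorphism $u$ \emph{special} if
\begin{equation}\label{special}
u\theta=\theta u,\qquad u^\dagger=-u,\qquad\Tr(au)=0\ \text{ for all }a\in F'.
\end{equation}
These conditions are preserved by Galois conjugation over $k$.

\para{CM points} A CM point $z\in X$ is the image of the fixed point of $E^\times$, for a CM quadratic extension $E\subset B$ of $F$. Let $\mathfrak f$ be the conductor of the order $\OO:=E\cap\OO_B$, and put
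$$D=D(z):=\Nm(\mathfrak d_{E/F}\mathfrak f^2).$$
Only finitely many orders have bounded $D$, and each has finitely many $\Gamma$-classes of embeddings in $\OO_B$. Hence $D\to\infty$ along any sequence of distinct CM points.

\begin{lemm}\label{basic}
Let $z\in X$ be a CM point.
\begin{enumerate}
\item The image of $z$ in $X_U$ has degree $\gg D^{1/2-\eps}$. In particular $|O(z)|\gg D^{1/2-\eps}$.
\item There is a nonzero special $b\in\End(A_z)$ with $b^2\in F$ and $\|b\|\ll D^{1/(2d)}$.
\item We have $\|\iota(z)\|\ll D^{1/(2d)}$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Shimura's reciprocity law, the degree is at least $|\mathrm{Pic}\,\OO|$. The index $[\OO_E^\times:\OO_F^\times]$ is bounded, and so is the regulator of $E$. Part 1 then follows from the Brauer--Siegel theorem and the class number formula for orders.

The set $\{x-\overline x: x\in\OO\}$ is an $\OO_F$-module of rank one, whose square is $\mathfrak d_{E/F}\mathfrak f^2$. By Minkowski's theorem it contains an element $b\neq0$ such that all conjugates of $b^2\in F$ are $O(D^{1/d})$. Left multiplication by $b$ commutes with the complex structure at $z$ and satisfies \eqref{special}. A multiple of $b$ by a fixed integer preserves the lattice. This proves part 2.

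The $4d$ pairs of simultaneous eigenvalues of $(b,\theta)$ on $V\otimes\C$ are distinct. So $b+i\theta$ has separable characteristic polynomial for some integer $0\le i\le(4d)^2$, which proves part 3.
\end{proof}

The next two propositions will be proved in \S~\ref{orbits}.

\begin{prop}\label{disperse}
For each place $v$ there is a constant $m_0$ such that, for all CM points $z\in X$ and all $m_0\le m\le\log D$,
$$|\{z'\in O(z):\lambda_v(z',\alpha)\geq m\}|\ll D^\eps\,(1+D^{1/2}e^{-m/3}).$$
\end{prop}

\begin{prop}\label{height}
For CM points $z\in X$ with $D$ sufficiently large, $h_\alpha(z)\gg\log D$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $0<\eta<1$ and let $D$ be large, so that no conjugate of $z$ lies in the finite set $\iota^{-1}(\iota(\alpha))$. By Proposition~\ref{approx} and Lemma~\ref{basic}, every $z'\in O(z)$ satisfies
$$\lambda_v(z',\alpha)\le\lambda_v(\iota(z'),\iota(\alpha))+O(1)\ll(\log D)^\kappa.$$
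By Proposition~\ref{disperse} and Lemma~\ref{basic}, the proportion of those with $\lambda_v(z',\alpha)\geq\eta\log D$ is $\ll D^{2\eps-\eta/3}$. Taking $\eps<\eta/6$, we find $h_{\alpha,v}(z)\le\eta\log D+o(1)$. As $\eta$ is arbitrary, the theorem follows from Proposition~\ref{height}.
\end{proof}

\section{Linear forms in $p$-adic periods}\label{periods}

We prove Theorem~\ref{C} by induction on $N:=\dim G$. There is nothing to prove if $Y=0$. So let $y:=\dim Y\geq1$ and $r:=N-y$. We assume that all abelian subvarieties of $G$ are defined over $k$.

\subsection{Notation and setup}
Let $p$ be the prime below $v$. Let $K_1$ be a finite extension of $k_v$ that contains all extensions of degree at most $d_0$, and over whose residue field $Y$ is defined. Let $K=K_1(\pi)$, where $\pi^2$ is a uniformiser of $K_1$. Let $\cG$ be the abelian scheme over $\OO_K$ extending $G$. We norm $\Omega(G)\otimes K$ by the lattice $\Omega(\cG)$, and we let $W\subset\Omega(G)\otimes K$ be the kernel of $\res_Y$.

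Embed $G$ in projective space by $k$-rational sections $s_0,s_1,\dots$ of a very ample line bundle $\cM$ on $\cG$, such that $s_0$ generates $\cM$ along the zero section. Choose $k$-rational local parameters $x=(x_1,\dots,x_N)$ at the origin, such that the completion of $\cG$ along the zero section has ring $\OO_K[[x]]$. By a \emph{monomial of degree $L$} we mean the expansion in $x$ of a product of $L$ of the functions $s_i/s_0$. For an invariant differential $\xi$, let $\ell_\xi$ be its formal primitive in $x$, vanishing at $0$. If $\|\xi\|\le1$, then $\ell_\xi(px)$ has integral coefficients.

\subsection{Functions on the tube}

\begin{lemm}\label{tube}
There is an integer $c_0\geq0$ with the following property. Let $\xi\in W$ with $\|\xi\|\le1$, and let $L,n\geq1$. Then the series
$$\mu(px)\cdot(p^{c_0}\ell_\xi(px))^j,\qquad\mu\text{ a monomial of degree }L,\quad j\geq0,$$
generate an $\OO_K$-submodule of $\OO_K[[x]]/\pi^n$ of length $\ll n^{r+1}L^y$, uniformly in $\xi$.
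\end{lemm}

\begin{proof}
Take the ideal of $Y$ in the model of $G$ over $\OO_{K_1}$, and let $J$ be its extension to $\cG$. Locally near $Y$ we have $J=(\pi^2,t_1,\dots,t_r)$, where the $t_i$ are part of a system of \'etale coordinates. Let $\cB\to\cG$ be the spectrum of the subalgebra of $\OO_\cG[1/\pi]$ generated by $\pi^{-1}J$. It is smooth over $\OO_K$, with the coordinates $t_i$ replaced by $t_i/\pi$.

Let $I\subset\OO_\cB$ be the ideal generated by $\pi^{-1}J$. Locally it is generated by the regular sequence $(\pi,t_1/\pi,\dots,t_r/\pi)$, and its zero scheme maps isomorphically to $Y$. The bundle $I/I^2$ is an extension of the conormal bundle of $Y$ in the special fibre of $\cG$ by $\OO_Y\cdot\pi$. This conormal bundle is trivial, because $Y$ is an abelian subvariety. Since $I^i/I^{i+1}=\mathrm{Sym}^i(I/I^2)$, the sheaf $\OO_\cB/I^n$ has a filtration with $\binom{n+r}{r+1}$ graded pieces, all isomorphic to $\OO_Y$. Hence
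\begin{equation}\label{length}
\mathrm{length}\,H^0(\cB,\cM^L\otimes\OO_\cB/I^n)\le\binom{n+r}{r+1}\,h^0(Y,\cM^L)\ll n^{r+1}L^y.
\end{equation}

As $Y$ is proper, $H^1_{\rm rig}(Y)$ is the de Rham cohomology of the tube $]Y[$ in $G_K^{\rm an}$, and $\res_Y$ is restriction to that tube. So for $\xi\in W$ we have $\xi=d\ell$ for an analytic function $\ell$ on $]Y[$, which we take to vanish at the origin. The generic fibre of the $\pi$-adic completion $\widehat\cB$ is the quasicompact subspace of $]Y[$ given locally by $|t_i|\le|\pi|$. Thus $\ell$ is bounded there, and $p^{c_0}\ell\in H^0(\widehat\cB,\OO)$ for some $c_0$. Applying this to a basis of the unit ball of $W$, we may choose $c_0$ independently of $\xi$.

Now consider the morphism $\mathrm{Spec}\,\OO_K[[x]]\to\cG$ given by substituting $px$ for $x$. It agrees with the zero section modulo $\pi^2$, so it pulls $J$ back into $(\pi^2)$. It therefore lifts to $\cB$, and the lift pulls $I$ back into $(\pi)$. Pulling back and dividing by $s_0^L$ gives a linear map from the module in \eqref{length} to $\OO_K[[x]]/\pi^n$. The pullback of $\ell$ is $\ell_\xi(px)$, since both have the same differential and vanish at $0$. So the image contains all the series in the statement.
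\end{proof}

\subsection{An interpolation determinant}
We use Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph} for the group $\Ga\times G$. Its connected algebraic subgroups are the products $\Ga^a\times H$, where $a\in\{0,1\}$ and $H\subset G$ is an abelian subvariety. The estimate provides a constant $C_0\geq1$, depending only on the embedded variety $G$, with the following property. Suppose that a polynomial of bidegree at most $(q,L)$ is not identically zero on $\Ga\times G$, but vanishes at the origin to order greater than $T$ along a subspace $\mathfrak w$ of the Lie algebra. Then there is a proper subgroup $H'=\Ga^a\times H$ such that
\begin{equation}\label{phil}
T^\rho\,q^aL^{\dim H}\deg H\le C_0\,qL^N,\qquad\rho:=\dim\mathfrak w/(\mathfrak w\cap\Lie H').
\end{equation}

Let $\omega$ be as in Theorem~\ref{C}. For an integer $q\geq2$, put
$$L:=\lceil q\,h(\omega)\rceil,\qquad T:=\lceil2C_0\,q^{1/N}L\rceil.$$
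\emph{Until $q$ is chosen, all implied constants are independent of $q$ and $\omega$.} Choose a maximal linearly independent set of monomials $\mu$ of degree $L$. Consider the matrix whose columns are indexed by the pairs $(\mu,j)$ with $0\le j<q$, and consist of the Taylor coefficients of $\mu\,\ell_\omega^j$ of total degree at most $T$. The number $M$ of columns satisfies $M\asymp qL^N$.

\begin{lemm}\label{zero}
Either this matrix has rank $M$, or $\omega$ vanishes on a nonzero abelian subvariety $H\subset G$ of degree at most $C_0q$.
\end{lemm}

\begin{proof}
A relation among the columns is a polynomial as above, with $\mathfrak w$ the graph of $\omega\colon\Lie G\to\Lie\Ga$. Consider the subgroup in \eqref{phil}.

If $a=1$, then $\rho=N-\dim H\geq1$. This gives $T/L\le C_0$, which is false. If $a=0$ and $\omega_{|H}\neq0$, then $\rho=N-\dim H+1$. This gives $T\le C_0q$, which is false too. So $a=0$, $\omega_{|H}=0$ and $\rho=N-\dim H$. Now \eqref{phil} reads $(T/L)^\rho\deg H\le C_0q$. This bounds $\deg H$, and it excludes $H=0$ because $(T/L)^N>C_0q$.
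\end{proof}

\begin{lemm}\label{liouville}
Any nonzero $M\times M$ minor $\Delta$ of the matrix satisfies $\mathrm{ord}_\pi(\Delta)\ll MT\log q$.
\end{lemm}

\begin{proof}
The functions $s_i/s_0$, and the coefficients of $dx_1,\dots,dx_N$ in the basis of $\Omega(G)$, are algebraic power series. By Eisenstein's theorem, there is an integer $c\geq2$ such that their Taylor coefficients of degree $i$, multiplied by $c^{i+1}$, are algebraic integers with conjugates at most $c^{2i+2}$. By Euler's identity, passing to a primitive introduces only the further denominator $i$ in degree $i$.

In a coefficient of degree at most $T$ of a product of fewer than $q$ primitives, the further denominators are products of fewer than $q$ positive integers with sum at most $T$. The $i$-th largest of these integers is at most $T/i$. So all such products divide
$$\prod_{i=1}^q\mathrm{lcm}(1,\dots,\lfloor T/i\rfloor)=\exp(O(T\log q)).$$

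Recall that $q\le L\le T$. After multiplication by a common positive integer of size $\exp(O(T\log q))$, each entry of the matrix is thus a polynomial of degree less than $q$ in the coordinates of $\omega$. Its coefficients lie in $\OO_k$, and the sum of their absolute values is $\exp(O(T\log q))$ at each infinite place. It follows that $\Delta$ has logarithmic height
$$\ll M\,(T\log q+q\,h(\omega)+\log M)\ll MT\log q.$$
Since $\Delta$ has bounded degree, the lemma follows from Liouville's inequality.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{C}]
Multiplying $\omega$ by a power of $p$ with exponent $O(h(\omega))$, we may assume that $\|\omega\|\le1$. Let $\xi\in W$ be an element nearest to $\omega$. Then $\|\xi\|\le1$ and $\|\omega-\xi\|\asymp\|\res_Y(\omega)\|$.

Suppose first that the matrix has a nonzero $M\times M$ minor. Replace each series $\mu\,\ell_\omega^j$ by $\mu(px)(p^{c_0}\ell_\omega(px))^j$. The new matrix has entries in $\OO_K$, and the minor is multiplied by a power of $p$ with exponent at most $M(T+c_0q)$. By Lemma~\ref{liouville}, there is a positive integer
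$$n\ll T\log q$$
such that the new minor $\Delta'$ satisfies $\mathrm{ord}_\pi(\Delta')\le Mn/2$. By the theory of elementary divisors, the new columns generate a module of length at least $Mn/2$ modulo $\pi^n$.

If $\|\omega-\xi\|\le|\pi|^n$, then $\ell_\omega(px)\equiv\ell_\xi(px)\pmod{\pi^n}$, and Lemma~\ref{tube} gives $Mn\ll n^{r+1}L^y$. Since $M\asymp qL^N$ and $n\ll q^{1/N}L\log q$, this implies
$$q^{y/N}\ll(\log q)^r.$$
We now fix $q$ so large that this inequality fails, which is possible because $y\geq1$. Then $\|\omega-\xi\|>|\pi|^n$ with $n\ll h(\omega)$, as required.

Suppose next that there is no such minor. By Lemma~\ref{zero}, $\omega$ vanishes on an abelian subvariety $H\neq0$ of degree at most $C_0q$. There are only finitely many such $H$. So $\omega$ is the pullback of a differential $\omega'$ on $G/H$ with $h(\omega')\ll h(\omega)$. Let $Y'$ be the image of $Y$ in the special fibre of $G/H$. The map $H^1_{\rm rig}(Y')\to H^1_{\rm rig}(Y)$ is injective and sends $\res_{Y'}(\omega')$ to $\res_Y(\omega)$. We conclude by the induction hypothesis for the finitely many pairs $(G/H,Y')$.
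\end{proof}

\section{The distance to CM points}\label{distance}

In this section we prove Proposition~\ref{approx}. Put $A:=A_\alpha$.

If $v\mid p$, we may assume that $p\nmid n$, because the maps changing the level are local analytic isomorphisms. The integral points of $\cA_{g,n}$ form an open and closed subset of $\cA_{g,n}(\kv)$ that contains all CM points. If $\alpha$ is not integral, no CM point is close to it. So for finite $v$ we assume from now on that $A$ has good reduction, with geometric special fibre $\overline A$.

\subsection{Comparison of nearby fibres}
Put $H:=H^1_{\rm dR}(A)\otimes\kv$, and
$$\cE:=\begin{cases}\End(\overline A)&\text{if $v$ is finite,}\\ \End(H_1(A(\kv),\Z))&\text{if $v$ is infinite.}\end{cases}$$
This ring is free of finite rank over $\Z$. It carries the involution $\dagger$, and it acts faithfully on $H$, with integer traces. Fix a norm $|\cdot|$ on $\cE\otimes\R$.

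\begin{lemm}\label{nearby}
Each algebraic point $z$ sufficiently close to $\alpha$ determines an embedding $\End(A_z)\to\cE$ and a compatible isomorphism $H^1_{\rm dR}(A_z)\otimes\kv\cong H$, both respecting the polarisations. Let $\Fil_z\subset H$ be the image of $\Omega(A_z)\otimes\kv$. Then:
\begin{enumerate}
\item the distance from $\Fil_z$ to $\Fil_\alpha$ in the Grassmannian is $\ll\exp(-\lambda_v(z,\alpha))$;
\item the map $z\mapsto\Fil_z$ is injective;
\item $|u|\ll\|u\|$ for all $u\in\End(A_z)$.
\end{enumerate}
\end{lemm}

\begin{proof}
For infinite $v$, we use parallel transport. The period map is a holomorphic immersion, which gives parts 1 and 2. The norm $\|u\|$ is the Hilbert--Schmidt norm for the Hodge metric at $z$, which varies continuously. This gives part 3.

For finite $v$, we have $z\equiv\alpha\pmod{p^m}$ for an integer $m\geq2$ with $p^{-m}\ll\exp(-\lambda_v(z,\alpha))$. The ideal $(p^2)$ has topologically nilpotent divided powers. So the crystalline nature of de Rham cohomology gives an isomorphism of the integral de Rham cohomologies, lifting the given one modulo $p^m$. After inverting $p$, it carries the action of an endomorphism to the action of its reduction on $H=H^1_{\rm rig}(\overline A)\otimes\kv$; see \cite[\S~2]{BO} and \cite[\S~1]{Be}. Part 1 follows, and part 2 is the theorem of Grothendieck and Messing \cite[Chapter V]{Me}. Part 3 holds because reduction preserves $\Tr(uu^\dagger)$, which is positive definite on $\cE$.
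\end{proof}

\subsection{From endomorphisms to linear forms}
At infinite places we use the following consequence of the theorem of Philippon and Waldschmidt \cite{PW} (see also \cite{Ga}). Fix finitely many periods of invariant differentials on an abelian variety over $\Qb$. Then any nonzero linear combination of them, with algebraic coefficients of bounded degree and logarithmic height at most $h\geq1$, has absolute value at least $\exp(-Ch^\kappa)$, for some constants $C$ and $\kappa$.

\begin{proof}[Proof of Proposition \ref{approx}]
We may assume that $z$ is close to $\alpha$. Let $u\in\End(A_z)$ realise the size $\|z\|$, and let $P$ be its characteristic polynomial on $\Omega(A_z)$. The roots of $P$ are algebraic integers of degree at most $2g$, with conjugates at most $\|z\|$. The eigenvalues of $u$ on $H$ are distinct, so
$$\mathrm{Ker}\,P(u)=\Fil_z.$$
Fix a basis $f_1,\dots,f_t$ of $\cE$. By part 3 of Lemma~\ref{nearby}, we can write $P(u)=\sum\beta_if_i$ in $\cE\otimes\Qb$, where the $\beta_i$ generate a field of bounded degree and have logarithmic height $\ll\log\|z\|$.

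Fix also a basis of $\Omega(A)$. Since $z\neq\alpha$, part 2 of the lemma shows that some element $\omega$ of this basis is not in $\Fil_z$. The operator $P(u)$ has norm $\ll\|z\|^g$ on $H$, so part 1 gives
\begin{equation}\label{small}
0<\Big\|\sum_i\beta_if_i^*\omega\Big\|\ll\|z\|^g\exp(-\lambda_v(z,\alpha)).
\end{equation}

Let $v$ be finite. Put $G=A^t$, let $Y$ be the image of $f=(f_1,\dots,f_t)\colon\overline A\to\overline G$, and put $\omega_\beta:=\sum\beta_i\,\mathrm{pr}_i^*\omega$. The vector in \eqref{small} is the image of $\res_Y(\omega_\beta)$ under the injective map $f^*\colon H^1_{\rm rig}(Y)\to H^1_{\rm rig}(\overline A)$. The pair $(G,Y)$ does not depend on $z$. By Theorem~\ref{C}, the vector has norm at least $\|z\|^{-C}$, and so $\lambda_v(z,\alpha)\ll\log\|z\|$.

Let $v$ be infinite. In a basis of integral cohomology, the coordinates of the vector in \eqref{small} are linear combinations of the periods of $\omega$. Their coefficients have bounded degree and logarithmic height $\ll\log\|z\|$. We conclude by applying the bound recalled above to a nonzero coordinate.
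\end{proof}

\section{Galois orbits on Shimura curves}\label{orbits}

We return to the notation of \S~\ref{setup}, and prove Propositions \ref{disperse} and \ref{height}.

\subsection{Special endomorphisms}
Fix a place $v$, and apply the constructions of \S~\ref{distance} at the point $\iota(\alpha)$. As there, we may assume good reduction if $v$ is finite. For $z\in X(\Qb)$ close to $\alpha$, the embedding $\End(A_z)\to\cE$ respects $\theta$. For infinite $v$ this holds by continuity. For finite $v$ it holds because $X$ maps to the integral moduli scheme that also records $\theta$, where $z$ and $\alpha$ have the same reduction.

Decompose $H$ into the planes $H_\sigma$ indexed by the embeddings $\sigma\colon F'\to\kv$. The polarisation pairs $H_\sigma$ with $H_{\overline\sigma}$. For exactly one pair $\{\sigma,\overline\sigma\}$, the spaces $\Fil_z\cap H_\sigma$ are lines; the other components of $\Fil_z$ are zero or everything, independently of $z$. We fix such a $\sigma$. Since $\Fil_z$ is isotropic, it is determined by the line $\Fil_{z,\sigma}:=\Fil_z\cap H_\sigma$.

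Let $\cL\subset\cE\otimes\Q$ be the $F$-vector space of elements satisfying \eqref{special}.

\begin{lemm}\label{quat}
The formula $(u,u'):=-\frac12(uu'+u'u)$ defines a nondegenerate $F$-valued bilinear form on $\cL$, which is totally positive definite if $v$ is finite. Either $\dim_F\cL\le1$, or $F\oplus\cL$ is a quaternion algebra over $F$ and $\cL$ spans $\mathfrak{sl}(H_\sigma)$.
\end{lemm}

\begin{proof}
An element of $\cL$ has trace zero on each of the planes. So $x=uu'+u'u$ acts on each by a scalar, that is, through $F'\otimes\kv$. Since $\Tr(ax)\in\Q$ for all $a\in F'$, we have $x\in F'$. Since $x^\dagger=x$, we have $x\in F$. The commutator $uu'-u'u$ lies in $\cL$, so $F\oplus\cL$ is an algebra.

If $v$ is infinite, $\cL$ is the Lie algebra of the special unitary group of a hermitian plane over $F'$, and the assertions are clear. If $v$ is finite, then $(u,u)=uu^\dagger$ is totally positive for $u\neq0$. The map $\cL\otimes_{F,\sigma}\kv\to\mathfrak{sl}(H_\sigma)$ preserves the forms, so it is injective. If $\cL$ contains two orthogonal nonzero vectors, their product is a third, and the map is bijective.
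\end{proof}

\subsection{Conjugates close to $\alpha$}
We will use the fact that a box with sides parallel to the axes in $F\otimes\R=\R^d$ contains $\ll1+\mathrm{vol}$ elements of $\OO_F$. Indeed, a box of volume less than $1$ contains at most one.

\begin{proof}[Proof of Proposition \ref{disperse}]
Put $R:=D^{1/(2d)}$. Let $b$ be as in Lemma~\ref{basic}, and put $\delta:=-b^2\in F^\times$. Each $z'\in O(z)$ carries a conjugate of $b$, which is special and has the same square. If $\lambda_v(z',\alpha)\geq m\geq m_0$, Lemma~\ref{nearby} turns it into an element
$$u\in\cL\cap\cE,\qquad(u,u)=\delta,\qquad|u|\ll R.$$
The line $\Fil_{z',\sigma}$ is one of the two eigenlines of $u$ on $H_\sigma$. By part 2 of that lemma, and because $\iota$ has bounded fibres, each $u$ comes from boundedly many $z'$. So it suffices to count the elements $u$.

If $\dim\cL\le1$ there are at most two. Otherwise, the $\OO_F$-span of $(F\oplus\cL)\cap\cE$ is an order in a quaternion algebra. Let $\Lambda$ be its lattice of pure quaternions. We will find $w\in\Lambda$, with $(w,w)$ totally positive and $|w|\ll D^{3d}$, such that $(u,w)$ takes only
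$$\ll1+R^de^{-m/3}$$
values on the elements to be counted. This suffices, because by Lemma~\ref{conic} each value is taken $\ll D^\eps$ times.

\para{Infinite places} Fix a CM point near $\alpha$, and let $w$ be one of its nonzero special endomorphisms. Let $\epsilon_{z'}$ be the involution of $H_\sigma$ that equals $+1$ and $-1$ on the two lines of the Hodge decomposition at $z'$. It depends real-analytically on $z'$, so $\epsilon_{z'}=\epsilon_\alpha+O(e^{-m})$. On $H_\sigma$ we have $u=\pm\sqrt{-\sigma(\delta)}\,\epsilon_{z'}$. Hence
$$\sigma((u,w))=\mp\tfrac12\sqrt{-\sigma(\delta)}\;\Tr(\epsilon_\alpha w\,|\,H_\sigma)+O(Re^{-m}).$$
The other conjugates of $(u,w)\in\frac12\OO_F$ are $O(R)$. So $(u,w)$ lies in one of two boxes of volume $\ll R^de^{-m}$.

\para{Finite places} Let $\omega$ generate $\Fil_{\alpha,\sigma}$, and put $\varphi(u):=\det(\omega,u^*\omega)$, computed in a fixed basis of $H_\sigma$. This form is $F$-linear via $\sigma$, and it is nonzero on $\cL$ by Lemma~\ref{quat}. The ring $\cE$ acts on $H$ by bounded operators, and $u$ preserves a line at distance $O(e^{-m})$ from $\Fil_{\alpha,\sigma}$. So for a suitable constant $C$, the elements to be counted lie in the $\OO_F$-lattice
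$$\Lambda':=\{u\in\Lambda:|\varphi(u)|_v\le Ce^{-m}\}.$$
Let $i:=[\Lambda:\Lambda']$. A fixed vector on which $\varphi$ is nonzero has order $\gg e^m$ in $\Lambda/\Lambda'$, and this group is killed by a power of $p$ that is $\ll e^m$. Hence $e^m\ll i\ll e^{3dm}\le D^{3d}$.

The $\OO_F$-dual of $\Lambda'$ has covolume $\asymp1/i$ in a real space of dimension $3d$. By Minkowski's theorem, it contains a vector $w_0\neq0$ with $|w_0|\ll i^{-1/(3d)}$. Then $(u,w_0)\in\OO_F$ has all its conjugates $\ll Ri^{-1/(3d)}$, so it takes $\ll1+R^di^{-1/3}$ values. We take $w=c\,i\,w_0$, where $c$ is a fixed positive integer that multiplies the dual of $\Lambda$ into $\Lambda$.
\end{proof}

\subsection{Global heights}
Take $U$ small enough that the components of the compactification of $X_U$ have genus at least $2$. We use the following facts, valid for all but finitely many primes $\fq$ of $F$; see \cite{Ca} and \cite[\S~3]{CV} (for $F=\Q$ they are classical). The compactified curve has a smooth proper model at $\fq$. A point with CM by a field in which $\fq$ is inert has supersingular reduction. The supersingular points are in bijection with the class set, of level $U$ away from $\fq$ and maximal level at $\fq$, of the totally definite quaternion algebra obtained from $B$ by switching the invariants at $\fq$ and at the split real place. By Eichler's mass formula, their number is at most $c_1\Nm\fq$ for a constant $c_1$.

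\begin{proof}[Proof of Proposition \ref{height}]
Fix a nonconstant $\phi\in F(X_U)$. Smooth proper models are unique, so for all but finitely many $\fq$ the function $\phi$ extends to a morphism from the above model to $\PP^1$. Let $x=\phi(z)$, and let $x_1,\dots,x_n$ be its conjugates over $F$. Then $n\gg D^{1/2-\eps}$ by Lemma~\ref{basic}, and $h(x)\ll h_\alpha(z)+1$.

Let $\gamma$ be as in Lemma~\ref{inert}. Consider a prime $\fq$ outside the exceptional set, inert in $E$ and prime to $\mathfrak f$, with $\Nm\fq\le D^{1/2-\gamma}$. By the reciprocity law, $\fq$ is unramified in the field generated by the $x_i$. At each place above $\fq$, the $x_i$ fall into at most $c_1\Nm\fq$ residue classes. By the Cauchy--Schwarz inequality, the number of ordered pairs $i\neq j$ with the same reduction is at least
$$\frac{n^2}{c_1\Nm\fq}-n\geq\frac{n^2}{2c_1\Nm\fq}$$
when $D$ is large.

By the product formula, the normalised sum over all places of the nonnegative numbers $\lambda_v(x_i,x_j)$ is $2h(x)+O(1)$. Averaging over the pairs $i\neq j$, we obtain
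$$2h(x)+O(1)\geq\frac1{2c_1d}\sum_\fq\frac{\log\Nm\fq}{\Nm\fq},$$
where the sum runs over the primes just considered. The primes dividing $\mathfrak f$ would contribute only $O(\log\log D)$. So the sum is $\gg\log D$ by Lemma~\ref{inert}.
\end{proof}

\para{Summary} Theorem~\ref{C} gives Proposition~\ref{approx} at finite places, and hence Theorem~\ref{A}. Proposition~\ref{approx} at all places, together with Propositions \ref{disperse} and \ref{height}, gives Theorem~\ref{B}. It remains to prove the two lemmas quoted in this section.

\appendix
\section{Counting lemmas}

\subsection{Points on conics}
Let $\Lambda$ be the lattice of pure quaternions in an order of a quaternion algebra over $F$. Fix a norm $|\cdot|$ on $\Lambda\otimes\R$, and put $(u,w)=-\frac12(uw+wu)$.

\begin{lemm}\label{conic}
Let $Z\geq1$, and let $w\in\Lambda$ with $|w|\le Z$ and $(w,w)$ totally positive. For any $\delta,t\in F$, the number of $u\in\Lambda$ with $|u|\le Z$, $(u,u)=\delta$ and $(u,w)=t$ is $\ll Z^\eps$, uniformly in $w$, $\delta$ and $t$.
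\end{lemm}

\begin{proof}
Put $u':=uw-wu$. It determines $u$, since $2uw=u'-2t$. It anticommutes with $w$, and its reduced norm is $\nu:=4(\delta(w,w)-t^2)$. The elements anticommuting with $w$ form a line over the CM field $F(w)$, and the nonzero ones are invertible. So there is at most one solution if $\nu=0$.

Otherwise, fix one solution $u_0$. Then $u'u_0'$ is an algebraic integer in $F(w)$ of relative norm $\nu^2$. The ideal it generates divides $\nu^2$, whose norm is $\ll Z^{4d\cdot2}$. By the divisor bound there are $\ll Z^\eps$ such ideals, uniformly in the field $F(w)$ of degree $2d$. Two generators of one ideal with the same relative norm differ by a unit of relative norm $1$. Such a unit is a root of unity, and their number is bounded.
\end{proof}

\subsection{Inert primes}
The next lemma is a variant of the classical passage from character sum estimates to small nonresidues.

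\begin{lemm}\label{inert}
There is a constant $0<\gamma<1/4$ such that, for all sufficiently large $D$ and all quadratic extensions $E/F$ with $\Nm\mathfrak d_{E/F}\le D$,
$$\sum_{\substack{\fq\text{ inert in }E\\ \Nm\fq\le D^{1/2-\gamma}}}\frac{\log\Nm\fq}{\Nm\fq}\gg\log D.$$
\end{lemm}

\begin{proof}
The subconvexity theorem of Michel and Venkatesh \cite[Theorem 1.1]{MV} bounds the central value of a Hecke $L$-function over $F$ by its analytic conductor to a power less than $1/4$. It gives $0<\gamma<1/4$ and an integer $j\geq2$ such that
$$\zeta_E(1/2+it)\ll(1+|t|)^{j-1}D^{1/4-\gamma}.$$
Summing over the ideals of $E$, define
$$M_l(T):=\sum_{\Nm\mathfrak a\le e^T}\frac{(T-\log\Nm\mathfrak a)^l}{l!\,\Nm\mathfrak a}=\frac1{2\pi i}\int_{\Re s=1}\zeta_E(1+s)\,e^{sT}\frac{ds}{s^{l+1}}.$$
For $l\in\{j,j+1\}$ we shift the contour to $\Re s=-1/2$. This gives a polynomial $P$ of degree at most $j+2$ such that
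\begin{equation}\label{poly}
M_{j+1}(T)=P(T)+O(1),\qquad M_j(T)=P'(T)+O(1)\qquad\text{for }T\geq(1/2-2\gamma)\log D.
\end{equation}

Put $Z:=(1/2-\gamma)\log D$. Suppose that the sum in the lemma is $o(Z)$ along a sequence of pairs $(E,D)$ with $D\to\infty$. Let $\psi(t)$ be the sum of $\log\Nm\mathfrak p/\Nm\mathfrak p^a$ over the prime powers $\mathfrak p^a$ of $E$ of norm at most $e^t$. The ramified primes contribute $O(\log\log D)$. So Mertens's theorem for $F$ gives $\psi(t)=2t+o(Z)$, uniformly for $0\le t\le Z$. Expanding $\log\Nm\mathfrak a$ as a sum over the prime powers dividing $\mathfrak a$, we find for $T\le Z$
\begin{equation}\label{cheb}
TM_j(T)-(j+1)M_{j+1}(T)=\int_0^TM_{j-1}(T-t)\psi(t)\,dt=2M_{j+1}(T)+o(ZM_j(T)).
\end{equation}

Let $s_0:=(1/2-2\gamma)/(1/2-\gamma)<1$. The function $M_{j+1}$ is increasing, and $M_{j+1}(Z)\geq Z^{j+1}/(j+1)!$. By \eqref{poly}, the polynomials $P(Zs)/M_{j+1}(Z)$ are therefore bounded on $[s_0,1]$. A subsequence converges to a polynomial $Q$ of degree at most $j+2$ with $Q(1)=1$. By \eqref{poly} and \eqref{cheb}, it satisfies $sQ'(s)=(j+3)Q(s)$. Thus $Q=s^{j+3}$, a contradiction.
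\end{proof}

\end{document}
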